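# Scaling exponent two in polynomial time for the Gaussian channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct codes for the power-constrained additive white Gaussian noise channel whose construction, encoding and decoding take polynomial time. At block length $N$ and gap $\Delta$ to capacity, their error probability is at most $N\exp(-cN\Delta^2/\log^3N)$. This matches the performance of unrestricted codes near capacity up to logarithmic factors. In particular, gap $O(\log^2N/\sqrt N)$ is achievable in polynomial time. The codes use two Gaussian random fields with explicitly matched covariances, and the decoder follows a family of nonlinear least squares problems.

## 1. Introduction

The channel is $Y=X+Z$, with $Z\sim\mathcal N(0,I_N)$ and $|X|^2\le NP$. Its capacity is $\mathsf C=\frac12\log(1+P)$; all logarithms are natural. To reach rate $\mathsf C-\Delta$ with small error probability $\varepsilon$, the best codes need block length of order $\Delta^{-2}\log(1/\varepsilon)$ [2–4]. The power of $1/\Delta$ is called the *scaling exponent*.

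Barron and Joseph [1] showed that superposition codes from a polynomial-size dictionary achieve error $e^{-cN\Delta^2}$, up to a polynomial prefactor. Their least squares decoder is not known to be efficient. The question is whether this performance is compatible with polynomial-time decoding.

### Previous results

- The efficient decoders for sparse superposition codes have proved gaps that shrink only inverse-logarithmically in $N$ [5–7].
- Forney's concatenated codes [8] have complexity exponential in a power of $1/\Delta$.
- Fong and Tan [9] proved that polar codes have scaling exponent at most $4.714$ on the Gaussian channel.
- Large-kernel polar codes reach exponent $2+a$ for every fixed $a>0$. This was proved for the erasure channel by Fazeli, Hassani, Mondelli and Vardy [10], and for binary-input symmetric channels by Guruswami, Riazanov and Ye [11].
- On every discrete memoryless channel, Wang and Duursma [12] obtain gap $N^{-\rho}$ and error $\exp(-N^\pi)$ whenever $\pi+2\rho<1$.

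The large-kernel bounds lose at least a constant factor at each level of a recursion, and generic kernels take time exponential in their size to decode. Letting the kernels grow therefore does not reduce the loss to a polylogarithmic factor.

### Main result

**Theorem 1.** Fix a rational $P>0$. There is a constant $K$ with the following property. Let $N\ge2$ and $0<\varepsilon<1/2$, and let $k$ be a positive integer with
$$k\log 2\le N\mathsf C-K\sqrt{N\log(N/\varepsilon)}\,(\log N)^{3/2}.$$
A randomized algorithm constructs a deterministic encoder $\{0,1\}^k\to\mathbb R^N$ and a deterministic decoder such that:

1. construction, encoding and decoding take $N^{O(1)}$ bit operations, uniformly in $k$ and $\varepsilon$;
2. every codeword satisfies the power constraint;
3. with probability at least $1-\varepsilon$ over the construction, the average block error probability is at most $\varepsilon$.

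Thus block length $\Delta^{-2}\log(1/\varepsilon)$ suffices up to a polylogarithmic factor. For fixed $\varepsilon$, length $O(\Delta^{-2}\log^4(1/\Delta))$ suffices. To my knowledge, these are the first polynomial-time codes for the Gaussian channel with scaling exponent exactly two, and no such result is known for the binary symmetric channel either.

The running time is a large polynomial. The theorem does not attain the dispersion constant, and I do not know how to remove the logarithms.

### Method

Data is represented by a point $x$ on a sphere. We transmit a random nonlinear function $V(x)$ and set aside a second function $U(x)$ to be sent later. The map $U$ is many-to-one, so describing $U(x)$ takes fewer bits than describing $x$. We design $U$ and $V$ so that the saving almost equals the capacity of the channel uses spent on $V(x)$, while $x$ remains efficiently recoverable. Repeating this step transmits the message.

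Gaussian fields were studied as encoders in [13, 14] and as random equation systems in [15]. Matching two components along the whole decoding trajectory is the principle behind capacity-achieving erasure codes [16] and the power allocation of [5]. Kac–Rice analysis of planted landscapes appears in [17, 18]. The main new ingredients are the matched covariances (1) and an exact change of variables in the Kac–Rice integral (Proposition 7). The latter is accurate to polynomial factors, which lets us work at the $N^{-1/2}$ scale.

**Conventions.** Constants in $O(\cdot),\lesssim,\asymp$, and the small constant $c$, depend only on $P$. The symbol $\mathrm{poly}$ denotes a fixed power of the dimension $d$, whose exponent depends only on constants already chosen.

## 2. Two matched Gaussian fields

Let $n=\alpha d$ be an integer, where $\alpha=1+\delta$ and
$$K_0\sqrt{(\log d)/d}\le\delta\le\delta_0 .$$
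Here $\delta_0$ is a small constant and $K_0$ a large one. Define $\sigma,\theta\in(0,1)$ by
$$\sigma^{-2}=1+\frac{P}{1+2\delta},\qquad (1-\theta)e^{\theta/\alpha}=\sigma^2 .$$
Both stay bounded away from $0$ and $1$. Put
$$\psi_1(q)=\frac{1-q}{1-\theta q}\,e^{(1-\theta)q/\alpha},\qquad \psi_2(q)=(1-\theta q)e^{\theta q/\alpha},\qquad \xi_i=1-\psi_i. \tag{1}$$
Then $\xi_i(0)=0$, and
$$\xi_1'(q)=(1-\theta)e^{(1-\theta)q/\alpha}\Big[\frac1{(1-\theta q)^2}-\frac1\alpha+\frac{(1-\theta)q}{\alpha(1-\theta q)}\Big],\qquad \xi_2'(q)=\frac{\theta}{\alpha}e^{\theta q/\alpha}(\delta+\theta q).$$
So both $\xi_i$ have nonnegative Taylor coefficients and radius of convergence at least $1/\theta$. On $[0,1]$,
$$\xi_i'(q)\asymp q+\delta,\qquad \xi_i''\asymp\xi_i'''\asymp1,\qquad \psi_1(q)\asymp1-q,\qquad\psi_2\asymp1 .$$
Also $\xi_1(1)=1$, $\xi_2(1)=1-\sigma^2$ and $\xi_1'(1)=e^{1/\alpha}/\sigma^2$. Since $\psi_1\psi_2=(1-q)e^{q/\alpha}$, we have the *matching identity*
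$$\alpha\sum_{i=1}^2\frac{\xi_i'(q)}{\psi_i(q)}=\frac{q+\delta}{1-q}. \tag{2}$$
Informally, the left side is the signal-to-noise ratio available to a decoder whose estimate has overlap $q$ with the truth. Sustaining that overlap requires $q/(1-q)$.

Let $F_1,\dots,F_{2n}$ be independent centered Gaussian fields on a ball of radius $1+c$ in $\mathbb R^{d+2}$. The first $n$ have *type* 1 and form the vector $U$. The others have type 2 and form $V$. A field of type $i$ has covariance
$$\mathbb E F_a(m)F_a(m')=\xi_i(m\cdot m').$$
Section 6.2 replaces these fields by objects of polynomial size. For a fixed unit vector $x$, the observation is
$$y=(U(x),\,V(x)+\sigma Z),\qquad Z\sim\mathcal N(0,I_n).$$

**Theorem 2.** For each $A\ge1$ there are a constant $A'$ and a polynomial-time algorithm such that the following holds for every fixed unit $x$, with probability at least $1-\mathrm{poly}\cdot e^{-cd\delta^2}$. Given $y$ and an evaluation oracle for the fields, both with arbitrary errors at most $d^{-A'}$, the algorithm returns $\hat x$ with $|\hat x-x|\le d^{-A}$.

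Sections 3–5 prove Theorem 2.

## 3. A family of least squares problems

Let $s_0=d^{-2A-8}$. For $s\in[s_0,1-s_0]$ write $v=1-s$. Fix a small constant $c_0\le1/8$, and let $\eta\in(0,s)$ be the unique solution of
$$v\eta(s\eta+\delta)=c_0\delta(s-\eta). \tag{3}$$
Set
$$q=q(s)=s-v\eta,\qquad \bar\rho^2=q-s^2=v(s-\eta),\qquad \nu_i(r)=1-2\xi_i(r)+\xi_i(q).$$
By (3), $v\eta\le c_0(s-\eta)$. Hence $s/2\le q\le s$ and $s-\eta\ge sv/2$.

From now on, $\xi_i'$ and $\xi_i''$ without an argument are evaluated at $q$. Define
$$b_i=\frac{v\xi_i'(s)}{\psi_i(s)},\quad \gamma_i=\frac{v^2\xi_i''(s)}{\psi_i(s)},\quad B_i=\frac{v\xi_i'}{\psi_i(s)},\quad E_i=\frac{v^2\xi_i''}{\psi_i(s)},\quad D_i=\frac{\nu_i(s)}{\psi_i(s)} .$$
Identity (2) and its derivative give
$$\alpha\sum b_i=s+\delta,\qquad \sum(b_i^2+\gamma_i)=1. \tag{4}$$
Define reference values
$$T^{-2}=\frac{\alpha\sum B_iD_i}{s-\eta},\qquad u_i^*=TB_i,\qquad \Gamma^*=\alpha T^2\sum D_iE_i,$$
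and the function
$$\Psi(z;u,\Gamma)=\frac1{1+z}-\alpha\sum_i\frac{u_i^2}{1+zu_i}-\Gamma .$$

**Lemma 3.** If $c_0$ is small enough, then:

(a) $T^{-2}=1+(1+\zeta)\delta/s$ with $c\le\zeta\le1/2$. In particular, $u_i^*\le T\le1-c\delta$.

(b) $T(s+\delta)-s\ge\delta\sqrt s/6$.

(c) $\Psi(0;u^*,\Gamma^*)\gtrsim\delta$, and $z_*\Psi(z_*;u^*,\Gamma^*)\gtrsim\delta$ for some $z_*\in(0,1]$.

*Proof.* Taylor's theorem gives $B_i=b_i-\eta\gamma_i+e_i$ and $D_i=1-\eta b_i+e_i'$. Here $0\le e_i\lesssim\eta^2v^2$, $0\le e_i'\lesssim\eta^2v$ and $e_1\gtrsim\eta^2v^2$. Thus
$$B_iD_i=b_i-\eta(b_i^2+\gamma_i)+\big[\eta^2b_i\gamma_i+e_i(1-\eta b_i)+B_ie_i'\big].$$
The bracket is nonnegative and $O(\eta^2v)$. For $i=1$ it is $\gtrsim\eta^2v(s+v^2)\gtrsim\eta^2v$. By (4),
$$\alpha\sum B_iD_i=s+\delta-\alpha\eta+\Omega,\qquad \Omega\asymp\eta^2v,$$
with constants independent of $c_0$. This gives the formula in (a) with
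$$\zeta=\frac{\delta v\eta+s\Omega}{\delta(s-\eta)}\asymp c_0,$$
by (3). Fix $c_0$ so that $\zeta\le1/2$. The last claim of (a) follows from $B_i\le b_i\le1$.

For (b), note that $T(s+\delta)+s\le3\sqrt s$ and
$$T^2(s+\delta)^2-s^2=s\delta\,\frac{(1-\zeta)s+\delta}{s+(1+\zeta)\delta}\ge\frac{s\delta}2.$$

For (c), put $\kappa=\Psi(0;u^*,\Gamma^*)=1-\alpha T^2\sum(B_i^2+D_iE_i)$. We have $B_i\le b_i$, $D_iE_i\le\gamma_i$, and
$$\gamma_1-D_1E_1=(\gamma_1-E_1)+(1-D_1)E_1\gtrsim\eta v^2+\eta sv=\eta v .$$
Also $1-\alpha T^2=\delta(v+\zeta)/(s+(1+\zeta)\delta)$. Hence (4) gives
$$\kappa\gtrsim\eta v+\frac{\delta}{s+\delta}\gtrsim\delta. \tag{5}$$

We claim that $\kappa^2\gtrsim\delta(v+\delta)$. This follows from (5) if $s\le\delta$ or $v\le\delta$, so assume neither holds. Then $\eta\le s/2$. Indeed, otherwise (3) gives $v(s\eta+\delta)<c_0\delta$, hence $v<1/8$, $s\eta>1/8$ and $v<\delta$. Now (5) and (3) give
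$$\kappa^2\gtrsim\eta v\cdot\frac{v(s\eta+\delta)}s=c_0\delta v\,\frac{s-\eta}s\gtrsim\delta v,$$
which proves the claim.

Next, for $z\ge0$,
$$(1+z)\Psi(z;u^*,\Gamma^*)\ge\kappa-z\Big[\alpha\sum u_i^{*2}(1-u_i^*)+\Gamma^*\Big].$$
The bracket is $O(v+\delta)$. This is clear for $s\le1/2$. For $s\ge1/2$ it follows from $\Gamma^*,u_2^*=O(v)$ and $1-u_1^*=O(v+\delta)$. Taking $z_*=c\sqrt{\delta/(v+\delta)}$ proves (c). ∎

A subscript $a$ on a type-dependent quantity refers to the type of $F_a$. Define weights and losses
$$w_i=\frac1{\psi_i(s)(1-u_i^*)},\qquad L_s(m)=\frac1{2d}\sum_{a=1}^{2n}w_a\big(y_a-F_a(m)\big)^2 .$$
We have $1\le w_i\le\mathrm{poly}$, and $q$ and $w_i$ have polynomially bounded derivatives in $s$. The decoder will follow critical points of $L_s$ on the sphere $|m|^2=q(s)$.

## 4. Critical points on a slice

For the analysis only, we also fix the overlap with $x$. Let $\rho_0=1/\mathrm{poly}$ be sufficiently small, and put
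$$\mathcal P=\{(s,\rho):s_0\le s\le1-s_0,\ \rho_0\le\rho\le\bar\rho(s)\}.$$
For $(s,\rho)\in\mathcal P$, let $r=\sqrt{q-\rho^2}\ge s$. The *slice*
$$\{m:|m|^2=q,\ m\cdot x=r\}$$
is a $d$-dimensional sphere of radius $\rho$. Its tangent space at $m$ is $\{m,x\}^\perp$.

### 4.1 Local variables

At a point $m$ of the slice, define $W_a=(R_a,\ell_a,j_a)$ by
$$R_a=y_a-F_a(m),\qquad \ell_a=\nabla F_a(m)\cdot\frac{m-rx}{\rho^2},\qquad j_a=\nabla F_a(m)\cdot\frac{qx-rm}{\rho^2}.$$
For fixed $m$ these are independent nondegenerate Gaussian vectors. Differentiating the covariance of the field gives
$$\operatorname{Cov}(W_a)=\begin{pmatrix}\nu_a(r)&-\xi_a'&\xi_a'(r)\\ -\xi_a'&\xi_a'/\rho^2+\xi_a''&-r\xi_a'/\rho^2\\ \xi_a'(r)&-r\xi_a'/\rho^2&q\xi_a'/\rho^2\end{pmatrix}. \tag{6}$$
Put $p_a=w_aR_a$ and
$$S=\frac1d\sum\xi_a'p_a^2,\qquad \lambda=\frac1d\sum p_a\ell_a,\qquad f=\frac1d\sum p_aj_a .$$
At a critical point of $L_s$ on the slice,
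$$-\nabla L_s(m)=\lambda m+fx .$$
Such a point is critical on the whole sphere $|m|^2=q$ exactly when $f=0$. The Hessian on the slice is
$$H=\nabla^2L_s|_{\{m,x\}^\perp}+\lambda I.$$

When $S>0$, define
$$t=\frac\rho{\sqrt S},\qquad \tau_i=tw_i\xi_i',\qquad u_i=\frac{\tau_i}{1+\tau_i},\qquad \mu=t\lambda,\qquad \Gamma=\frac{t^2}d\sum\xi_a''p_a^2 .$$
The weights were chosen so that $u_i=u_i^*$ for both types when $t=vT$. We use two measures of stability:
$$\mathfrak a=\min\Big\{\mu-2\Gamma+\alpha\sum u_i(1-u_i),\ 1-u_1,\ 1-u_2\Big\},$$
$$\mathcal E=\mu+\alpha\sum\frac{u_i}{1+z_*u_i}-(1+z_*)\Gamma-\frac1{1+z_*}.$$
Set $\mathfrak a=0$ when $S=0$. If $\mathfrak a\ge1/d$, then $t\lesssim d/\delta$ and $S\ge1/\mathrm{poly}$.

The change of variables is
$$\tilde W_a=(\tilde R_a,\tilde\ell_a,\tilde j_a)=W_a-tp_a\operatorname{Cov}(W_a,\ell_a). \tag{7}$$
Thus $\tilde R_a=(1+\tau_a)R_a$ and $tp_a=u_a\tilde R_a/\xi_a'$. Substitution gives
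$$\rho^2=\frac1d\sum\frac{u_a^2\tilde R_a^2}{\xi_a'},\qquad \mu=1+\Gamma+\frac1d\sum\frac{u_a\tilde R_a\tilde\ell_a}{\xi_a'},\qquad tf=-r+\frac1d\sum\frac{u_a\tilde R_a\tilde j_a}{\xi_a'}. \tag{8}$$

Let $\beta=c_1\delta$, with $c_1$ a small constant. Constants in $O(\beta)$ will not depend on $c_1$. Call $m$ *typical* if, for each type, each empirical second moment of the $n$ vectors $\tilde W_a$ differs from the corresponding entry of (6) by at most $\beta$ times the product of the two standard deviations.

### 4.2 Properties of typical points

**Lemma 4.** At a typical point:

(a) $\mathfrak a\gtrsim\delta$, $\mathcal E\gtrsim\delta$ and $\Gamma\lesssim1$, with constants independent of small $c_1$.

(b) $f\ge1/\mathrm{poly}$ if $\rho=\bar\rho$, and $f\le-1/\mathrm{poly}$ if $\rho=\rho_0$.

(c) If $s=s_0$, then $\mu\ge1/2$ and $S\gtrsim\delta$.

*Proof.* Write $1\pm\beta$ for a number in $[1-\beta,1+\beta]$. Typicality gives
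$$\rho^2=(1\pm\beta)\,\alpha\sum\frac{u_i^2\nu_i(r)}{\xi_i'},\qquad \Gamma=(1\pm\beta)\,\alpha\sum\frac{u_i^2\nu_i(r)\xi_i''}{\xi_i'^2}. \tag{9}$$
In particular, $u_i\sqrt{\nu_i(r)/\xi_i'}\lesssim\rho$. Also $\rho^2\xi_i''/\xi_i'\lesssim1$, since $\rho^2\le q$. Hence $\Gamma\lesssim1$, and (6) and (8) give
$$\mu=1+\Gamma-\alpha\sum u_i+O(\beta),\qquad tf=\alpha\sum\frac{u_i\xi_i'(r)}{\xi_i'}-r+O(\beta\sqrt q). \tag{10}$$

We will use the inequality
$$r\nu_i(r)\ge\xi_i'(r)(q-r^2)\qquad(q\le r\le1). \tag{11}$$
To prove it, regard the difference of the two sides as a function of $q$. Its derivative is $r\xi_i'(q)-\xi_i'(r)\le0$. Its value at $q=r$ is $r[\psi_i(r)-(1-r)\xi_i'(r)]$, which is nonnegative by convexity of $\xi_i$.

By (11), $\nu_i(r)/(q-r^2)$ is nondecreasing in $r\in[s,\sqrt q)$ and is at least $\xi_i'$. Define
$$\pi_i=\frac{\alpha u_i^{*2}\nu_i(s)}{\xi_i'\bar\rho^2}=\frac{\alpha T^2B_iD_i}{s-\eta},\qquad \chi_i=\frac{u_i}{u_i^*}.$$
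Then $\pi_1+\pi_2=1$ and $\pi_i\ge\alpha u_i^{*2}$. By (9) and the monotonicity just noted, $\sum\pi_i\chi_i^2\le1+2\beta$. Both numbers $\chi_i-1$ have the sign of $t-vT$, so
$$\sum\pi_i(\chi_i^2-1)_+\le2\beta .$$
We also have $\nu_i(r)\le\nu_i(s)$ and $\Gamma^*=\sum\pi_i\bar\rho^2\xi_i''/\xi_i'$. It follows that
$$u_i^2\le u_i^{*2}+2\beta,\qquad \Gamma\le\Gamma^*+O(\beta). \tag{12}$$
Consequently $\Psi(z;u,\Gamma)\ge\Psi(z;u^*,\Gamma^*)-O(\beta)$ for $z\ge0$.

By (10), the first entry in the definition of $\mathfrak a$ is $\Psi(0;u,\Gamma)+O(\beta)$, and $\mathcal E=z_*\Psi(z_*;u,\Gamma)+O(\beta)$. Lemma 3 and (12) now give (a).

If $\rho=\bar\rho$, then $r=s$, and (9) also gives $\sum\pi_i(1-\chi_i)_+\le2\beta$. Since $b_i\asymp B_i$ and $D_i\ge1-\eta$,
$$\frac{\alpha Tb_i}{\pi_i}=\frac{b_i(s-\eta)}{TB_iD_i}\lesssim\frac sT\lesssim\sqrt q .$$
By (10), (4) and Lemma 3(b),
$$tf=\alpha T\sum\chi_ib_i-s+O(\beta\sqrt q)\ge T(s+\delta)-s-O(\beta\sqrt q)\gtrsim\delta\sqrt q .$$

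For the other edge, expanding $\xi_i$ in monomials gives $\nu_i(r)\ge\xi_i'(0)(1-\sqrt q)^2\ge1/\mathrm{poly}$, uniformly in $\rho$. So (9) gives $u_i\le\mathrm{poly}\cdot\rho$. For $\rho=\rho_0$ small enough, (10) then gives $tf\le-\sqrt q/2$. Since $t\le\mathrm{poly}$ by (a), this proves (b).

If $s=s_0$, then $u_i^*\le s_0+\delta$, so the $u_i$ are small by (12). Thus $\mu\ge1/2$ by (10). Finally, $p_a=w_a(1-u_a)\tilde R_a$ and $\nu_2(r)\ge\sigma^2$, so $S\gtrsim\delta$. ∎

### 4.3 Two random matrix estimates

Let $G$ be a symmetric $d\times d$ Gaussian matrix with independent centered entries, of variance $1$ above the diagonal and $2$ on it.

**Lemma 5.** Let $g_l$ be independent standard Gaussian vectors in $\mathbb R^d$, independent of $G$. Let $\varphi_k$ be the Taylor coefficients of $\varphi(z)=e^{az-bz^2/2}\prod_l(1+c_lz)$, where $b\ge0$. Then
$$\mathbb E\det\Big(aI+\sqrt b\,G+\sum c_lg_lg_l^{\mathsf T}\Big)^2=\frac{d!\,(d+2)!}6\big(3\varphi_d^2-4\varphi_{d+1}\varphi_{d-1}+\varphi_{d+2}\varphi_{d-2}\big).$$

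*Proof.* First let $a=b=0$. By Cauchy–Binet, the determinant is $\sum_{|I|=d}c_I\det(g_I)^2$, where $c_I=\prod_{l\in I}c_l$. Suppose $|I\cap J|=d-j$. Applying Gram–Schmidt to the common vectors first gives
$$\mathbb E\big[\det(g_I)^2\det(g_J)^2\big]=(j!)^2\prod_{i=j+1}^di(i+2)=\frac{d!\,(d+2)!}{(j+1)(j+2)} .$$
A monomial with $d-j$ squared and $2j$ unsquared variables occurs $\binom{2j}{j+l}$ times in $\varphi_{d+l}\varphi_{d-l}$. The formula follows from
$$3\binom{2j}j-4\binom{2j}{j+1}+\binom{2j}{j+2}=\frac6{(j+1)(j+2)}\binom{2j}j .$$
For general $a,b$, append $2M$ coefficients equal to $a/(2M)$, and $M$ coefficients equal to each of $\pm\sqrt{b/(2M)}$. Let $M\to\infty$. The added matrix converges to $aI+\sqrt b\,G$ in distribution and in all moments. The added factors of $\varphi$ converge to $e^{az-bz^2/2}$. ∎

**Lemma 6.** Fix the variables $W$. Let $Z_1,Z_2$ be $(n-1)\times d$ standard Gaussian matrices and $g$ a standard Gaussian vector, independent of each other and of $G$. For $0\le\tau_0\le\max(\tau_1,\tau_2)$, put
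$$Q=\mu I+\tfrac1d\big(\tau_1Z_1^{\mathsf T}Z_1+\tau_2Z_2^{\mathsf T}Z_2+\tau_0gg^{\mathsf T}\big)+\sqrt{\Gamma/d}\;G .$$

(a) If $\mathfrak a>1/d$, then $(\mathbb E\det Q^2)^{1/2}\le\mathrm{poly}\cdot e^{d(\mu-1-\Gamma/2)}\prod_{a=1}^{2n}(1+\tau_a)$.

(b) If $\Gamma\lesssim1$, then $\lambda_{\min}(Q)\ge\mathcal E-O(\beta)$ with probability $1-O(e^{-cd\beta^2})$.

*Proof.* (a) Apply Lemma 5 to $dQ$. Here $\varphi(z)=(1+\tau_0z)\hat\varphi(z)$, where
$$\hat\varphi(z)=e^{d\mu z-d\Gamma z^2/2}\prod_{i=1}^2(1+\tau_iz)^{n-1}.$$
For $|z|=1$ and $\chi=\operatorname{Re}z$,
$$\log|\hat\varphi(z)|=d\mu\chi-d\Gamma(\chi^2-\tfrac12)+\frac{n-1}2\sum\log(1+\tau_i^2+2\tau_i\chi).$$
This is concave in $\chi$. Its derivative at $\chi=1$ is
$$d(\mu-2\Gamma)+(n-1)\sum u_i(1-u_i)\ge d\mathfrak a-\tfrac12>0.$$
So $|\varphi|$ is largest on the unit circle at $z=1$, and Cauchy's estimate gives $|\varphi_k|\le\varphi(1)$. Stirling's formula finishes the proof.

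(b) Put $a_i=\sqrt\alpha\,u_i/(1+z_*u_i)$ and $a^2=a_1^2+a_2^2$. Let $\omega$ range over unit vectors, and let $\mathbf v=(\mathbf v_1,\mathbf v_2)$ range over pairs with $|\mathbf v_i|=a_i$. With new independent standard Gaussians $g_0,g',g''$ of the appropriate dimensions, define
$$X_{\omega,\mathbf v}=2\sum\mathbf v_i\cdot Z_i\omega+\sqrt\Gamma\,\omega^{\mathsf T}G\omega+\sqrt{4a^2+2\Gamma}\,g_0,\qquad Y_{\omega,\mathbf v}=2\mathbf v\cdot g'+2\sqrt{a^2+\Gamma}\;\omega\cdot g''.$$
The covariance of $X$ minus that of $Y$ is
$$4(a^2-\mathbf v\cdot\mathbf v')(1-\omega\cdot\omega')+2\Gamma(1-\omega\cdot\omega')^2 .$$
This is nonnegative and vanishes when $\omega=\omega'$. Under these conditions, Gordon's inequality [19] says that $\min_\omega\max_{\mathbf v}X$ stochastically dominates $\min_\omega\max_{\mathbf v}Y$.

Use $\tau_i|Z_i\omega|^2/d\ge2\mathbf v_i\cdot Z_i\omega/\sqrt d-a_i^2/\tau_i$ and concentration of Gaussian norms. With the stated probability,
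$$\lambda_{\min}(Q)\ge\mu+\sum\big(2\sqrt\alpha\,a_i-a_i^2/\tau_i\big)-2\sqrt{a^2+\Gamma}-O(\beta).$$
Since $2\sqrt{a^2+\Gamma}\le(1+z_*)(a^2+\Gamma)+1/(1+z_*)$, the right side is at least $\mathcal E-O(\beta)$. ∎

We now fix $c_1$ small enough that, at typical points, the lower bound in Lemma 6(b) is $\gtrsim\delta$.

### 4.4 Counting critical points

**Proposition 7.** Fix $(s,\rho)\in\mathcal P$. With probability at least $1-\mathrm{poly}\cdot e^{-cd\delta^2}$, every nondegenerate critical point on the slice with $\mathfrak a>1/d$ is typical and has $H\succeq d^{-2}I$.

*Proof.* **Conditional law of the Hessian.** Fix $m$. For tangent vectors $\omega,\omega'$, the covariance of $F_a(m+\omega)$ and $F_a(m+\omega')$ is $\xi_a(q+\omega\cdot\omega')$. The covariance of $F_a(m+\omega)$ with the field on $\operatorname{span}(m,x)$ does not depend on $\omega$. So the tangential gradient of $F_a$, its tangential Hessian, and $W_a$ are independent. The first two have the laws of $\sqrt{\xi_a'}\,g_a$ and $\sqrt{\xi_a''}\,G$.

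Given $W$, the gradient of $L_s$ on the slice is therefore $\mathcal N(0,(S/d)I_d)$, and
$$tH=\mu I+\frac1d\sum\tau_ag_ag_a^{\mathsf T}+\sqrt{\Gamma/d}\;G .$$
Conditioning on zero gradient multiplies the matrix with rows $g_a$ by a projection $\Pi$ of corank one. The matrix $\Pi\operatorname{diag}(\tau_a)\Pi$ has $n-1$ eigenvalues $\tau_1$, $n-1$ eigenvalues $\tau_2$, one zero eigenvalue, and one more in $[0,\max\tau_i]$. So, conditionally, $tH$ has the law of the matrix $Q$ in Lemma 6.

**The Kac–Rice bound.** Call a point *bad* if $\mathfrak a>1/d$ and it is atypical or has $\lambda_{\min}(H)<d^{-2}$. This is an open condition. Let $\mathcal B_\epsilon$ be a $d$-dimensional ball of radius $\epsilon$. By a local change of variables, the number of bad nondegenerate critical points is at most
$$\liminf_{\epsilon\to0}\frac1{\operatorname{vol}\mathcal B_\epsilon}\int_{\rm slice}|\det H|\,\mathbf 1\{|\operatorname{grad}L_s|<\epsilon,\ \text{bad}\}.$$
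Take expectations, using Fatou's lemma, invariance under rotations fixing $x$, and dominated convergence. The last applies because $S$ is bounded below on $\{\mathfrak a>1/d\}$. By Cauchy–Schwarz, the expected number is at most
$$\rho^d|\mathbb S^d|\int_{\mathfrak a>1/d}\phi(W)\Big(\frac d{2\pi S}\Big)^{d/2}t^{-d}\,(\mathbb E\det Q^2)^{1/2}\,\mathsf p(W)^{1/2}\,dW. \tag{13}$$
Here $\phi$ is the Gaussian density of $W$. The function $\mathsf p(W)$ equals $1$ if $\tilde W$ is atypical, and equals $\mathbb P(\lambda_{\min}(Q)\le td^{-2})$ otherwise.

In the typical case, $td^{-2}\lesssim1/(d\delta)\le\delta/K_0^2$. Lemmas 4(a) and 6(b) then give $\mathsf p(W)=O(e^{-cd\delta^2})$.

**Cancellation.** Since $t=\rho/\sqrt S$, Stirling's formula gives
$$\rho^d|\mathbb S^d|\Big(\frac d{2\pi S}\Big)^{d/2}t^{-d}\lesssim e^{d/2}.$$
Expanding the Gaussian quadratic form using (7) gives
$$\frac{\phi(W)}{\phi(\tilde W)}=\exp\sum_a\Big(-tp_a\ell_a+\tfrac12t^2p_a^2\operatorname{Var}\ell_a\Big)=e^{d(-\mu+1/2+\Gamma/2)} .$$
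These two exponentials exactly cancel the one in Lemma 6(a). So (13) is at most
$$\mathrm{poly}\int_{\mathfrak a>1/d}\phi(\tilde W)\,\mathsf p(W)^{1/2}\prod_a(1+\tau_a)\,dW. \tag{14}$$

The map $W\mapsto\tilde W$ is injective. Indeed, for fixed $\tilde R$, the right side of the first equation in (8) is strictly increasing in $t$, so it determines $t$.

The map shifts $(\ell,j)$ by a function of $R$, so its Jacobian is that of $R\mapsto\tilde R$. The derivative of this map is diagonal plus rank one, with determinant
$$\prod_a(1+\tau_a)\cdot\Big(1-\frac1{dS}\sum u_a\xi_a'p_a^2\Big)\ge\frac1d\prod_a(1+\tau_a).$$
Thus (14) is at most $\mathrm{poly}\int\phi(\tilde W)\,\mathsf p^{1/2}\,d\tilde W$. Under $\phi$, atypicality has probability $O(e^{-cd\beta^2})$ by Bernstein's inequality. Markov's inequality completes the proof. ∎

## 5. Proof of Theorem 2

With probability at least $1-e^{-d}$, all $|y_a|$ are at most $d$, and so are the operator norms of all derivatives of all $F_a$ of order at most three, throughout the ball. This follows from Gaussian concentration, since Dudley's entropy bound shows that each supremum has mean $O(\sqrt d)$.

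We work on this event. All the local quantities above are then poly-Lipschitz in $(s,m)$ within distance $1/\mathrm{poly}$ of any point with $\mathfrak a\ge1/d$.

### 5.1 A surface of minimizers

Apply Proposition 7 on a sufficiently fine inverse-polynomial grid in $\mathcal P$, including grids on its edges. The union bound costs a polynomial factor. Define
$$\mathcal Z=\{(s,\rho,m):\ m\text{ is critical on the slice }(s,\rho),\ \mathfrak a\ge2/d,\ H\succeq d^{-3}I\}.$$

Take a point of $\mathcal Z$. The implicit function theorem moves it to a nondegenerate critical point on a nearby grid slice. The displacement is at most $\mathrm{poly}$ times the mesh, so the new point has $\mathfrak a>1/d$. Proposition 7 and Lemma 4 apply there. Moving back, the original point satisfies
$$\mathfrak a\gtrsim\delta,\qquad H\succeq\tfrac12d^{-2}I .$$
It also satisfies Lemma 4(b) and (c), up to a factor of two.

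Both inequalities defining $\mathcal Z$ are therefore strict on $\mathcal Z$. Hence the projection $\mathcal Z\to\mathcal P$ is a local homeomorphism. The set $\mathcal Z$ is also compact.

We next show that $\mathcal Z$ is nonempty. Take $s=1/2$ and $m_0=\sqrt q\,x$. Given the residuals at $m_0$, the component of $\nabla L_s(m_0)$ orthogonal to $x$ is $\mathcal N(0,(S/d)I_{d+1})$. With probability $1-O(e^{-cd})$, we have $S\gtrsim1$ and this component has norm at least $\sqrt S/2$.

Let $m$ minimize $L_s$ on the slice of radius $\rho_0$. Then $|m-m_0|\le2\rho_0$, so $|\lambda|\rho_0\ge\sqrt S/3$ if $\rho_0$ is small enough. In particular, $|\lambda|$ is much larger than $\|\nabla^2L_s\|$. Since $H\succeq0$, we get $\lambda>0$, $H\succeq I$ and $\mu\ge1/3$. Also $t=O(\rho_0)$, so $u_i$ and $\Gamma$ are negligible and $\mathfrak a\ge1/4$. This point belongs to $\mathcal Z$.

Thus $\mathcal Z$ is a covering space of the topological rectangle $\mathcal P$, and has a continuous section $m(s,\rho)$. By the implicit function theorem, the section is poly-Lipschitz. Put
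$$\Sigma=\{(s,m(s,\rho)):(s,\rho)\in\mathcal P\}.$$

On $\Sigma$, the function $f$ is negative along $\rho=\rho_0$ and positive along $\rho=\bar\rho$. A closed set separating two opposite sides of a rectangle contains a connected set joining the other two. So there is a connected set $\mathcal C\subset\Sigma$ on which $f=0$ and which joins $s=s_0$ to $s=1-s_0$.

### 5.2 Finding the starting point

Let $(s_0,m)\in\mathcal C$. By Lemma 4(c), $\lambda>0$ and
$$|\nabla L_{s_0}(m)|=\lambda\sqrt q\ge\mu\sqrt S\gtrsim\sqrt\delta.$$
So $m$ is a fixed point of the map
$$m'\mapsto-\sqrt q\;\frac{\nabla L_{s_0}(m')}{|\nabla L_{s_0}(m')|}.$$
At $s_0$ the weights are $O(1)$, so $\|\nabla^2L_{s_0}\|\lesssim d^2$, while $\sqrt q\le d^{-4}$. The map is therefore a $\frac12$-contraction of the ball of radius $\sqrt q$. Iteration finds $m$ to any inverse-polynomial accuracy.

### 5.3 Exploring the critical set

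The set $\mathcal C$ may fold or branch, so we explore it exhaustively. Let $\Pi_m$ be the projection onto $m^\perp$, and put
$$\Xi_s(m)=\big(\Pi_m\nabla L_s(m),\ |m|^2-q(s)\big).$$
The decoder can compute this map, and it vanishes on $\mathcal C$. At a point of $\mathcal C$, the derivative of its first component, compressed to $\{m,x\}^\perp$, is $H$. Hence $D_m\Xi_s$ has at most two singular values below $d^{-3}$ there.

Choose a sufficiently small step $h=1/\mathrm{poly}$. Store the starting point, computed to accuracy $h^2$. Process each stored point $(s,m)$ once, as follows.

1. Compute $J=D_m\Xi_s(m)$. Let $E$ be spanned by right singular vectors for its two smallest singular values.
2. Enumerate $s'$ in an $h^2$-net of $[s-2h,s+2h]\cap[s_0,1-s_0]$, and $\omega_0$ in an $h^2$-net of the ball of radius $2h$ in $E$.
3. For each pair, find $\omega_1\in E^\perp$ minimizing $|\Xi_{s'}(m)+J(\omega_0+\omega_1)|$, and put $m'=m+\omega_0+\omega_1$.
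4. Store $(s',m')$ if $|m'-m|\le3h$, $|\Xi_{s'}(m')|\le h^{3/2}$, and no stored point is within distance $h$ of $(s',m')$.

Return the stored vector with the largest $s$. Derivatives are computed by finite differences. The arguments below tolerate errors $h^2$ in the computed quantities, so inverse-polynomial accuracy in $y$ and the oracle suffices.

*Every stored point is within $h^{5/4}$ of a point of $\Sigma$ with $|f|\le h^{5/4}$.* We use induction. Such points of $\Sigma$ are at distance $1/\mathrm{poly}$ from the edges $\rho=\rho_0$ and $\rho=\bar\rho$, by Lemma 4(b).

Rescale a newly stored $m'$ to squared norm $q(s')$. This moves it by at most $\mathrm{poly}\cdot h^{3/2}$. By the inductive hypothesis, it then lies on a slice $(s',\rho')\in\mathcal P$, within $\mathrm{poly}\cdot h$ of $m(s',\rho')$. On this neighborhood the Hessian on the slice is at least $d^{-3}I/2$. The gradient test therefore improves the distance to $\mathrm{poly}\cdot h^{3/2}$. At $m(s',\rho')$ we have $|\Xi_{s'}|=|f|\rho'/\sqrt{q(s')}$, so $|f|\le\mathrm{poly}\cdot h^{3/2}$. For small $h$, both bounds are at most $h^{5/4}$.

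*The algorithm takes polynomial time.* The stored points are $h$-separated and lie within $h^{5/4}$ of a poly-Lipschitz image of a bounded planar set. There are at most $\mathrm{poly}/h^2$ of them.

*The algorithm covers $\mathcal C$.* Suppose $(s^*,m^*)\in\mathcal C$ is within $2h$ of a stored point $(s,m)$. Choose $s'$ within $h^2$ of $s^*$, and $\omega_0$ within $h^2$ of the projection of $m^*-m$ onto $E$. Taylor's theorem gives
$$|\Xi_{s'}(m)+J(m^*-m)|\le\mathrm{poly}\cdot h^2.$$
The singular values of $J$ on $E^\perp$ are at least $d^{-3}/2$, so $|m'-m^*|\le\mathrm{poly}\cdot h^2$. This candidate passes the first two tests in step 4. Consequently $(s^*,m^*)$ is within $3h/2$ of a stored point. The points of $\mathcal C$ within $2h$ of the final stored set thus form a nonempty open and closed subset of $\mathcal C$, which must be all of $\mathcal C$.

The output therefore has $s\ge1-s_0-2h$ and lies within $h^{5/4}$ of $\Sigma$. On $\Sigma$,
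$$|m-x|^2=1-2r+q\le1-s.$$
So the output is within $d^{-A}$ of $x$. ∎

## 6. From recovery to communication

### 6.1 Converting volume into bits

We use the following form of reversible integer mapping [20]. Using a Jacobian to account for description length is related to local bits-back coding [21].

**Lemma 8.** Let $M$ be an $n\times n$ matrix with $|\det M|\ge1$ and $\|M\|,\|M^{-1}\|\le\mathrm{poly}$. There is an injection $\Phi:\mathbb Z^n\to\mathbb Z^n$, computable and invertible in polynomial time, with $|\Phi(z)-Mz|\le\mathrm{poly}$ for all $|z|\le2^d$.

*Proof.* Write $M=aO_1DO_2$, with $a\ge1$, $O_i$ orthogonal, and $D$ positive diagonal of determinant one. Each $O_i$ is a product of $O(n^2)$ coordinate-plane rotations and at most one sign change.

Order the diagonal of $D$ so that the partial sums of its logarithms are $O(\log d)$. This is possible because they sum to zero. Then $D$ is a product of $n-1$ maps $\operatorname{diag}(b,1/b)$, each acting on two coordinates. All partial products in these factorizations have polynomial norm.

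Each two-coordinate factor is a product of at most four shears with polynomially bounded coefficients. Replace each shear by the integer bijection $z_i\mapsto z_i+\lfloor bz_j\rfloor$. Replace multiplication by $a$ by the injection $z\mapsto\lfloor az\rfloor$. There are polynomially many rounding errors, each amplified by at most a polynomial factor. Polynomially many bits of precision suffice. ∎

**Proposition 9.** There are integers $k_{\rm in}=O(d\log d)$ and $k_{\rm out}$ with
$$(k_{\rm in}-k_{\rm out})\log2=n\mathsf C-O(\delta d\log d),$$
and polynomial-time algorithms sharing a polynomial-length random seed, with the following properties.

The encoder maps $k_{\rm in}$ bits to $n$ channel inputs of energy at most $nP$, together with a string of $k_{\rm out}$ bits. Given that string and the channel output, the decoder recovers the input. For each input, the failure probability over the seed and noise is at most $\mathrm{poly}\cdot e^{-cd\delta^2}$.

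*Proof.* We first allow oracle access to the fields.

**Representation.** Let $h=d^{-B}$, with $B$ a sufficiently large constant. No factor $\mathrm{poly}$ in the error estimates of this subsection depends on $B$. Assume the oracle has error at most $h^3$.

Identify the input with a point $z\in\mathbb Z^{d+1}$ satisfying $|hz|\le1-1/d$. Integer points in a ball of polynomial radius can be ranked and unranked in polynomial time, by dynamic programming on the squared norm. Put
$$x=\big(hz,\sqrt{1-|hz|^2}\big),\qquad \bar U(\zeta)=U\big(\zeta,\sqrt{1-|\zeta|^2}\big),\qquad \gamma^2=\xi_1'(1)\,d/e .$$
Transmit $V(x)/\sigma$.

Except with probability $O(e^{-cd\delta^2})$, the following hold, where $J=D\bar U(hz)$:
$$|V(x)/\sigma|^2\le\tfrac{1+\delta}{1+2\delta}nP,\quad |U(x)|^2\le(1+\delta)n,\quad J^{\mathsf T}J\succeq4I,\quad \det(J^{\mathsf T}J)\ge4\gamma^{2(d+1)}. \tag{15}$$
The first two are chi-square bounds. For the others, write $J=\sqrt{\xi_1'(1)}\,G_0E_0$, where $G_0$ is an $n\times(d+1)$ standard Gaussian matrix and $E_0^{\mathsf T}E_0\succeq I$. The third follows from the standard estimate
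$$\mathbb P\big(\sigma_{\min}(G_0)\le\sqrt n-\sqrt{d+1}-b\big)\le e^{-b^2/2}.$$
Finally, $\det(G_0^{\mathsf T}G_0)$ is a product of independent chi-square variables with $n-d,\dots,n$ degrees of freedom. Markov's inequality applied to its reciprocal gives
$$\mathbb P\big(\det(G_0^{\mathsf T}G_0)<(d+1)!\big)\le\binom{n-2}{d+1}^{-1}\le2^{3-\delta d},$$
which implies the fourth.

**Encoding the remainder.** Let $b\asymp h^{-1/2}$ be a multiple of $d+2$. Consider the shifts $o=ib/(d+2)$ for $0\le i\le d+1$. Each coordinate of $z$ is at distance less than $b/(2d+4)$ from $o+b\mathbb Z$ for at most one shift. So some shift keeps all coordinates at least that far away. Choose such a shift, and round each coordinate of $z$ down to $o+b\mathbb Z$ to obtain $z_0$.

Compute approximations $U_0$ to $\bar U(hz_0)$ and $J_0$ to $D\bar U(hz_0)$. Complete $J_0/\gamma$ to a square matrix $M$ by appending an orthonormal basis of the orthogonal complement of its range. By (15), Lemma 8 applies to $M$. Set
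$$z'=\lfloor U_0/(\gamma h)\rfloor+\Phi(z-z_0,0)\in\mathbb Z^n .$$
Since $h|z-z_0|\le\mathrm{poly}\cdot\sqrt h$, Taylor's theorem gives
$$|\gamma hz'-U(x)|\le\mathrm{poly}\cdot h. \tag{16}$$
Thus $|z'|\le(1+\delta)\sqrt n/(\gamma h)=\sigma e^{O(\delta)}/h$. The output string describes $z'$ and the shift. If any step fails or the energy exceeds $nP$, the encoder outputs zeros.

A ball of radius $R\ge j^2$ in $\mathbb R^j$ contains $\exp\{\frac j2\log(2\pi eR^2/j)+O(\log j)\}$ integer points. Comparing the input and output balls gives
$$(k_{\rm in}-k_{\rm out})\log2=d\log(1/\sigma)-O(\delta d\log d)=n\mathsf C-O(\delta d\log d).$$

**Decoding.** By (16), the decoder knows $y$ to accuracy $\mathrm{poly}\cdot h$. Apply Theorem 2 with $A=10$. Let $\zeta$ be the first $d+1$ coordinates of the result. Let $\hat J^+$ be the pseudoinverse of an approximation to $D\bar U(\zeta)$. Keeping $\hat J^+$ fixed, iterate
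$$\zeta\leftarrow\zeta+\hat J^+\big(\gamma hz'-\bar U(\zeta)\big).$$
Near $hz$, the second derivative of $\bar U$ has norm $O(d^3)$. By (15) and (16), each iteration halves the error, up to an additive $\mathrm{poly}\cdot h$.

After $O(\log d)$ iterations the decoder knows $z$ to within $\mathrm{poly}$. For large $B$ this is less than $b/(2d+4)$, so it determines $z_0$. The decoder now repeats the encoder's computation of $U_0$, $J_0$ and $\Phi$, and inverts $\Phi$ to recover $z$.

### 6.2 Replacing the fields by a finite seed

The encoder and decoder together make polynomially many scalar queries. These lie in a fixed finite grid $\mathcal G$ with $\log|\mathcal G|\le\mathrm{poly}$.

Add independent $\mathcal N(0,\varsigma^2)$ noise to each answer, where $\varsigma=h^4$, and round to a multiple of $\varsigma$. The oracle error is at most $h^3$, except with probability $e^{-d}$.

The added noises belong to the seed. When the decoder repeats the encoder's computation at $z_0$, it uses the same noises and so obtains identical answers. In the analysis we declare failure if it finds the wrong $z_0$, so this repetition involves no new queries.

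We approximate the fields by the random features of Kar and Karnick [22]. Fix an inverse-polynomial accuracy $\epsilon'$. The coefficients of $\xi_i$ decay geometrically, so truncation at degree $O(\log d)$ changes the covariance by at most $\epsilon'$. For independent random sign vectors $\omega_l$, the feature $\phi(m)=\prod_{l=1}^j(\omega_l\cdot m)$ satisfies
$$\mathbb E\phi(m)\phi(m')=(m\cdot m')^j,\qquad \mathbb E\phi(m)^4\le(3|m|^4)^j\le\mathrm{poly}.$$
Clipping $\phi$ at a large polynomial level changes the first expectation by at most $\epsilon'$.

Take polynomially many independent clipped features of each degree. By Hoeffding's inequality and a union bound, their empirical covariances are within $\epsilon'$ of their means on all of $\mathcal G^2$, except with probability $e^{-d}$. Combine these features with independent Gaussian coefficients, with variances given by the Taylor coefficients of $\xi_i$ divided by the number of features. Given the features, this yields independent Gaussian fields $\hat F_a$ whose covariances are within $O(\epsilon')$ of the ideal ones on $\mathcal G^2$.

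Now fix the input and the channel noise. Each query is determined by the earlier answers. So the density of the unrounded answers, at a given answer vector, is the Gaussian density with covariance $\mathsf K+\varsigma^2I$. Here $\mathsf K$ is the field covariance at the queries prescribed by that vector.

By a union bound over $\mathcal G$, all answers are polynomially bounded except with probability $e^{-d}$. On such answer vectors, the densities for $\hat F$ and $F$ have log ratio at most $\mathrm{poly}\cdot\epsilon'/\varsigma^4$, with the polynomial independent of $\epsilon'$. Choose $\epsilon'$ to make this at most $1$. The failure probability then grows by at most a factor $e$, plus $O(e^{-d})$.

Finally, store the Gaussian coefficients and added noises to finite precision. Outside an event of probability $O(e^{-d})$, the underlying standard Gaussians are all at most $d$ in absolute value. Given the coefficients, perturbing an unrounded answer by at most $\epsilon''$ changes the probability of each relevant rounding cell by a factor $1+O(d\epsilon''/\varsigma)$. For small inverse-polynomial $\epsilon''$, the product of these factors is at most $2$.

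The resulting seed can be sampled in polynomial time with exponentially small statistical error. Cutting off both algorithms at their time bounds completes the proof of Proposition 9. ∎

### 6.3 Proof of Theorem 1

We chain blocks and decode backwards, a device used for example in [23]. Put $\Lambda=\log(N/\varepsilon)$. Since $k$ is positive, the hypothesis of the theorem implies $\Lambda\log^3N\lesssim N$. Choose large constants $K_1,K_2,K_3$, in that order.

Maintain a string of pending bits, initially the message. When it has length $D$, set
$$d=\Big\lfloor\frac D{K_2\log N}\Big\rfloor,\qquad n=d+\big\lceil K_1\sqrt{\Lambda d}\,\big\rceil .$$
While $d\ge K_3\Lambda\log^2N$, apply Proposition 9 with a fresh seed. Transmit its $n$ symbols, and replace the first $k_{\rm in}$ pending bits by its $k_{\rm out}$ output bits.

The constants ensure the following:

- $K_1$ gives the lower bound on $\delta$ and makes each block's failure probability at most $\varepsilon^2/(2N)$.
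- $K_2$ gives $k_{\rm in}\le D$ and $d\le N$.
- $K_3$ gives $\delta\le\delta_0$ and $k_{\rm in}-k_{\rm out}\gtrsim d$.

Each block therefore multiplies $D$ by at most $1-c/\log N$. The dimensions $d_j$ of the successive blocks satisfy
$$\sum_j\sqrt{d_j}\lesssim\log N\sqrt{N/\log N}.$$
Summing the savings in Proposition 9 gives
$$\mathsf C\sum_jn_j\le k\log2+O\Big(\sqrt\Lambda\,\log N\sum_j\sqrt{d_j}\Big)\le k\log2+O\big(\sqrt{N\Lambda}\,(\log N)^{3/2}\big).$$

At the end, $O(\Lambda\log^3N)$ bits remain. Send them with a Justesen code [24], which has constant rate and corrects a constant fraction of errors in polynomial time. Use the signals $\pm\sqrt P$, each repeated a constant number of times. After padding, this has error at most $\varepsilon^2/2$ and takes
$$O(\Lambda\log^3N)=O\big(\sqrt{N\Lambda}\,(\log N)^{3/2}\big)$$
channel uses. For $K$ large, the total length is at most $N$. Pad with zeros. Every block satisfies the power constraint.

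The decoder first recovers the final pending string, and then inverts the blocks in reverse order. Each block's true input is independent of its own seed and channel noise. A union bound therefore shows that every message has error probability at most $\varepsilon^2$, averaged over the seeds.

The construction algorithm samples the seeds and fixes them. By Markov's inequality, with probability at least $1-\varepsilon$ the resulting deterministic code has average error probability at most $\varepsilon$. ∎
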